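\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\AM}{AM}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\scR}{\mathcal{R}}
\newcommand{\sfZ}{\mathsf{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
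\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{$Z$-critical K\"ahler metrics at finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dervan conjectured that a polarised manifold admits a $Z$-critical K\"ahler metric precisely when it is $Z$-stable. We prove a uniform version of this conjecture for polarised surfaces, throughout an explicit region of central charges and without any perturbative hypothesis. In all dimensions, for central charges of degree two in the canonical class, we show that existence is equivalent to coercivity of the $Z$-energy, that the solution is unique, and that existence implies $Z$-stability. The equation is fully nonlinear of sixth order. The main new tools are a convex extension of the $Z$-energy and an a priori estimate for its critical points.
\end{abstract}

\maketitle

\section{Introduction}

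The Yau--Tian--Donaldson conjecture relates constant scalar curvature K\"ahler (cscK) metrics on a polarised manifold $(X,L)$ to K-stability. Its uniform version is now a theorem. Chen--Cheng \cite{CC} showed that coercivity of the Mabuchi functional implies existence. Algebraic characterisations of coercivity were then given by Boucksom--Jonsson \cite{BJ}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tru}, following work of Li \cite{Li}. Uniformity cannot be omitted in general \cite{Liu}.

Dervan \cite{Der} proposed that K-stability is a limit point of a whole space of stability conditions, just as slope stability is a limit of Bridgeland stability. To a \emph{central charge} $Z$ he associates a notion of \emph{$Z$-stability} and a partial differential equation, whose solutions are the \emph{$Z$-critical K\"ahler metrics}.

\begin{conjecture}[{\cite[Conjecture 1.1]{Der}}]\label{conj}
A smooth polarised variety with discrete automorphism group admits a $Z$-critical K\"ahler metric if and only if it is $Z$-stable.
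\end{conjecture}

The conjecture is intended for a ``large volume'' region of central charges, which is expected to be explicit, and possibly with a uniform notion of stability. The evidence in \cite{Der} is asymptotic. For a family $Z_k$ with $k\gg0$, solutions are constructed by perturbing a cscK metric on a smooth degeneration of $(X,L)$, and stability is deduced for the test configurations lying in its Kuranishi family. Later work has developed the moment map interpretation and the Futaki invariants of the equation \cite{DH,Cor}. For the deformed Hermitian Yang--Mills equation, the analogue for line bundles, there is a global theory which began with surfaces \cite{JY,GChen}. We know of no such theory for $Z$-critical metrics. The obstacle is that the equation has order six.

Here we develop a global theory for \emph{quadratic} central charges
$$Z(X,L)=z_0L^n+z_1L^{n-1}\cdot K_X+z_2L^{n-2}\cdot K_X^2,\qquad n=\dim X\geq 2.$$
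On a surface, every central charge which is admissible in the sense of \cite{Der} has this form. The $Z$-critical equation is then the model equation of \cite{Der},
\begin{equation}\label{intro-eqn}
S(\omega)+\frac{1}{2na}\left(S(\omega)^2-|\Ric\omega|^2-2\Delta S(\omega)\right)=\mathrm{const},
\end{equation}
where $a$ is a number computed from $Z$ and $L$. The cscK equation is the limit $a\to\infty$. Apart from a sign convention, our \emph{large volume region} is given by
$$a>0,\qquad aL-K_X\text{ is ample}.$$
We call a K\"ahler metric a \emph{subsolution} if $S(\omega)>-na$; a notion of this kind was asked for in \cite{Der}. Our main result is the following.

\begin{theorem}\label{thm-surface}
Let $(X,L)$ be a smooth polarised surface with discrete automorphism group, and let $Z$ be a quadratic central charge in the large volume region. Then $c_1(L)$ contains a $Z$-critical subsolution if and only if $(X,L)$ is uniformly $Z$-stable.
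\end{theorem}

Most of the theory holds in every dimension.

\begin{theorem}\label{thm-main}
Let $(X,L)$ be a smooth polarised variety of dimension $n\geq2$ with discrete automorphism group, and let $Z$ be a quadratic central charge in the large volume region.
\begin{enumerate}[(i)]
\item There is a $Z$-critical subsolution in $c_1(L)$ if and only if the $Z$-energy is coercive.
\item There is at most one such metric, and it is a global minimiser of the $Z$-energy.
\item If it exists, then $(X,L)$ is uniformly $Z$-stable, and in particular $Z$-stable.
\end{enumerate}
\end{theorem}

Neither theorem assumes that $(X,L)$ is K-semistable. Parts (i) and (ii) hold for arbitrary K\"ahler classes. They give a global picture of wall-crossing, with at most two walls.

\begin{corollary}\label{cor-walls}
Let $(X,L)$ be as in Theorem \ref{thm-main}. Among the $a>0$ with $aL-K_X$ ample, those for which \eqref{intro-eqn} is solved by a subsolution form a possibly empty open interval. This interval is unbounded if $(X,L)$ admits a cscK metric, and only if $(X,L)$ is K-semistable.
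\end{corollary}

Theorem \ref{thm-surface} differs from the letter of Conjecture \ref{conj} in two ways. Firstly, we use the test configurations and invariants of \cite{Der}, but we require the stability inequality to hold uniformly, and also for nearby polarisations and central charges (Definition \ref{def-uniform}). Secondly, the subsolution condition replaces the positivity condition imposed in \cite{Der}; Remark \ref{rem-positivity} and Example \ref{ex-deformed} compare the two. We do not prove that stability implies existence when $n\geq3$, and we do not treat central charges of higher degree in $K_X$.

The proof has three steps.
\begin{enumerate}[(i)]
\item We extend the $Z$-energy to pairs consisting of a K\"ahler metric and a volume form dominating its own. The extension is convex along approximate geodesics when the volume form is interpolated harmonically. This leads to uniqueness, coercivity and stability.
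\item We prove an a priori estimate for \eqref{intro-eqn}. It rests on a Bochner identity in which the uncontrolled terms cancel exactly, and on a non-collapsing inequality obtained by slicing with complex lines.
\item On a surface without a solution, we construct a geodesic ray which is shadowed by solutions of twisted equations. We compare the Ricci iteration of these solutions with the minimal model programme for test configurations approximating the ray. The invariants defining $Z$-stability appear as the second derivative of the volume along this programme.
\end{enumerate}

\subsection*{Relation to earlier work}
The $Z$-energy of \eqref{intro-eqn} combines the Mabuchi functional with the functional $E_1$ of Chen--Tian \cite{CT}, which was studied in the anticanonical class by Song--Weinkove \cite{SW}. The weight in our Bochner identity is the one used by Chen--Cheng \cite{CC} for their gradient estimate, although our $C^0$-estimate is different from theirs. Approximate geodesics were used to prove convexity of the Mabuchi functional by Chen--Li--P\u{a}un \cite{CLP}, and our proof of uniqueness adapts the perturbation argument of Berman--Berndtsson \cite{BB}. Step (iii) follows the variational strategy of Berman--Boucksom--Jonsson \cite{BBJ} and Li \cite{Li}. It uses Rubinstein's Ricci iteration \cite{Rub}, and Li--Xu's idea of running the minimal model programme on a test configuration \cite{LX}. Darvas--Zhang \cite{DZ} used the first order behaviour of a closely related iteration, and of the corresponding volumes, in the cscK problem. We need the second order behaviour.

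\section{$Z$-stability and $Z$-critical K\"ahler metrics}

\subsection{Stability conditions}

Let $(X,L)$ be a smooth polarised variety of dimension $n\geq2$. As in \cite{Der}, a test configuration $(\X,\L)$ is normal, $K_\X$ is $\Q$-Cartier and $\L$ is relatively ample. Intersection numbers are computed on the canonical compactification over $\pr^1$, or on a resolution dominating $X\times\pr^1$. The norm
$$\|(\X,\L)\|=\L\cdot L^n-\frac{\L^{n+1}}{n+1}$$
is positive unless $(\X,\L)$ is trivial \cite{BHJ17}. A quadratic central charge is a triple $Z=(z_0,z_1,z_2)\in\C^3$ with $Z(X,L)\neq0$. Its value on a test configuration is
$$Z(\X,\L)=\sum_{j=0}^2\frac{z_j}{n+1-j}\,\L^{n+1-j}\cdot K_{\X/\pr^1}^j,$$
and $(X,L)$ is \emph{$Z$-stable} if $\Ima(Z(\X,\L)/Z(X,L))>0$ for all non-trivial test configurations.

\begin{definition}\label{def-uniform}
We say that $(X,L)$ is \emph{uniformly $Z$-stable} if there is a $\delta>0$ such that
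$$\Ima\left(\frac{Z'(\X,\L)}{Z'(X,L')}\right)\geq\delta\|(\X,\L)\|$$
for all $(L',Z')$ in a neighbourhood of $(L,Z)$ in $N^1(X)_\Q\times\C^3$, and all test configurations $(\X,\L)$ for $(X,L')$.
\end{definition}

Put $\vartheta=\arg Z(X,L)$ and $y_j=\Ima(e^{-i\vartheta}z_j)$.

\begin{definition}
We say that $Z$ lies in the \emph{large volume region} if $y_2<0<y_1$ and $N=aL-K_X$ is ample, where
$$a=-\frac{(n-1)y_1}{2ny_2}.$$
\end{definition}

For the families in \cite{Der} one has $z_j=\rho_{n-j}k^{n-j}$, with $\rho_n=i$ and $\Rea\rho_{n-1}<0<\Rea\rho_{n-2}$. Then $a$ grows linearly in $k$, so $Z_k$ lies in the large volume region for $k$ beyond an explicit bound.

Write $V=L^n$ and define
\begin{equation}\label{def-c}
c=\frac{n(n-1)N^2\cdot L^{n-2}+2naN\cdot L^{n-1}}{V}>0,
\end{equation}
$$\sfZ_a(\X,\L)=-n(a\L-K_{\X/\pr^1})^2\cdot\L^{n-1}+\frac{c}{n+1}\L^{n+1}.$$
Then
\begin{equation}\label{normalised}
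\Ima\left(\frac{Z(\X,\L)}{Z(X,L)}\right)=\frac{|y_2|}{n(n-1)|Z(X,L)|}\,\sfZ_a(\X,\L).
\end{equation}
Indeed, the coefficients of the terms involving $K_{\X/\pr^1}$ agree, and both sides are unchanged when a fibre is added to $\L$. We can vary $y_1$ freely while keeping $z_2$ and $Z(X,L)$ fixed. So uniform $Z$-stability says that $\sfZ_{a'}\geq\delta\|\cdot\|$ for some $\delta>0$ and all $(L',a')$ near $(L,a)$.

\subsection{$Z$-critical K\"ahler metrics}

We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\Ric\omega=-dd^c\log\omega^n$, $S=\Lambda_\omega\Ric\omega$ and $\Delta=\Lambda_\omega dd^c$. In a unitary frame, $\la\nabla u,\nabla v\ra=u_jv_{\bar j}$. The $Z$-critical equation of \cite{Der} is $\Ima(e^{-i\vartheta}\tilde Z(\omega))=0$, where
$$\tilde Z(\omega)=z_0-z_1\frac Sn+z_2\frac{S^2-|\Ric\omega|^2-2\Delta S}{n(n-1)}.$$
This is \eqref{intro-eqn}. In terms of
$$\chi=\Ric\omega+a\omega\in c_1(N),\qquad\sigma=\Lambda_\omega\chi=S+na,$$
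it becomes
\begin{equation}\label{main-eqn}
\sigma^2-|\chi|^2+2a\sigma-2\Delta\sigma=c.
\end{equation}

\begin{definition}
A K\"ahler metric is a \emph{subsolution} if $\sigma>0$.
\end{definition}

\begin{remark}\label{rem-positivity}
By Proposition \ref{linear} below, this condition makes the Hessian of the $Z$-energy positive, in line with the finite dimensional notion of a subsolution in \cite{DerGIT}. In \cite{Der} one requires instead that $\Rea(e^{-i\vartheta}\tilde Z(\omega))>0$. If $z_1/z_2$ is real, this holds automatically for a solution, since $\tilde Z(\omega)$ is then constant.
\end{remark}

\begin{example}\label{ex-deformed}
On a surface, the deformed cscK equation of \cite{Der} corresponds to $Z=(i,-2,-i)$. Here $y_2<0$ if and only if $K_X\cdot L<0$, and
$$a=\frac{L^2-K_X^2}{-4K_X\cdot L}.$$
Thus on a del Pezzo surface our results apply whenever $L^2>K_X^2$. For a solution, the positivity condition of \cite{Der} reads $S>0$. At a minimum of $S$ the equation gives $S^2/4+2aS\geq1$, so $S>0$ if and only if $S>-2a$. The two conditions therefore agree.
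\end{example}

\section{$Z$-critical metrics and coercivity}

Here we prove Theorem \ref{thm-main}. We allow any K\"ahler class $\alpha$ in place of $c_1(L)$. We assume that $a>0$, that $N=c_1(X)+a\alpha$ is K\"ahler, and that $X$ has no non-constant holomorphy potentials. For $\alpha=c_1(L)$ the last condition is discreteness of the automorphism group. By the Aubin--Yau theorem there is a K\"ahler metric $\omega_0\in\alpha$ with
$$\chi_0=\Ric\omega_0+a\omega_0>0.$$
We write $\omega_\phi=\omega_0+dd^c\phi$ and $\omega_\phi^n=e^F\omega_0^n$. Norms and Laplacians are those of the metric $\omega=\omega_\phi$ under discussion.

\subsection{Preliminaries on Deligne functionals}

Let $\eta_i=\eta_i^0+dd^cu_i$ be closed real $(1,1)$-forms with given reference forms and potentials. Their Deligne functional is
$$\la\eta_0,\dots,\eta_n\ra=\sum_i\int_Xu_i\,\eta_0^0\wedge\dots\wedge\eta_{i-1}^0\wedge\eta_{i+1}\wedge\dots\wedge\eta_n.$$
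It is symmetric and multilinear, and we write repeated entries as powers. We use three standard properties; see \cite[Section 3.1]{Der} and \cite[Lemma 3.9]{BHJ19}.
\begin{enumerate}[(D1)]
\item Adding $v$ to $u_0$ adds $\int v\,\eta_1\wedge\dots\wedge\eta_n$.
\item In a family, $dd^c\la\eta_0,\dots,\eta_n\ra$ is the fibre integral of $\eta_0\wedge\dots\wedge\eta_n$.
\item Let $\L_0,\dots,\L_n$ be $\Q$-line bundles on a smooth equivariant model of $X\times\C^*$ over $\C$, with smooth $S^1$-invariant metrics. Let $\eta_{i,t}$ be their curvatures on the fibre over $w=e^{-t/2}$, identified with $X$ by the action. Then $\la\eta_{0,t},\dots,\eta_{n,t}\ra=t\,\L_0\cdots\L_n+O(1)$ as $t\to\infty$.
\end{enumerate}
Our reference forms are always linear combinations of $\omega_0$ and $\chi_0$. We set
$$\AM(\phi)=\frac{\la\omega_\phi^{n+1}\ra}{n+1},\qquad J(\phi)=\int_X\phi\,\omega_0^n-\AM(\phi).$$
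If $\sup\phi=0$, then $J=-\AM+O(1)$ and $\int(|\nabla\phi|^2+|\phi|)\omega_\phi^n\leq C(1+J)$. A functional is \emph{coercive} if it is at least $\delta J-C$ for some $\delta>0$.

\subsection{The $Z$-energy}

The continuity method will require a twisted equation. Let $\mu\geq0$ be a smooth $(n,n)$-form of mass $mV$. We always assume that
$$c_\mu=c-m>0.$$
By a \emph{solution} for $(a,\mu)$ we mean a K\"ahler metric with $\sigma>0$ and
\begin{equation}\label{twisted}
\sigma^2-|\chi|^2+2a\sigma-2\Delta\sigma=c_\mu+\frac{\mu}{\omega^n}.
\end{equation}
If \eqref{twisted} holds and $\sigma\geq0$, then
\begin{equation}\label{min-principle}
(\min\sigma)^2+2a\min\sigma\geq c_\mu,
\end{equation}
by evaluating at a minimum. So the condition $\sigma>0$ is closed among metrics satisfying \eqref{twisted}.

Put $f=F-a\phi$, so that $\chi=\chi_0-dd^cf$.

\begin{definition}
A \emph{pair} $(\phi,h)$ consists of a smooth K\"ahler potential $\phi$ and a smooth function $h\geq f$. Writing $\chi_h=\chi_0-dd^ch$, we define
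$$\hat E_\mu(\phi,h)=-n\la\chi_h^2,\omega_\phi^{n-1}\ra+c_\mu\AM(\phi)+\int_X\phi\,\mu,\qquad E_\mu(\phi)=\hat E_\mu(\phi,f).$$
\end{definition}

Thus a pair is a K\"ahler metric together with a volume form $e^{h+a\phi}\omega_0^n\geq\omega_\phi^n$. For $\mu=0$ we drop the subscript; $E$ is then a positive multiple of the $Z$-energy of \cite{Der}. By \eqref{def-c}, $\hat E_\mu$ is unchanged when $(\phi,h)$ is replaced by $(\phi+k,h-ak)$ with $k$ constant. By (D1), its variation at $h=f$ is
\begin{equation}\label{variation}
\int\dot\phi\left(c_\mu+\frac{\mu}{\omega^n}-\sigma^2+|\chi|^2-2a\sigma+2\Delta\sigma\right)\omega^n+2\int(\dot h-\dot f)\,\sigma\,\omega^n,
\end{equation}
since $\dot f=\Delta\dot\phi-a\dot\phi$. Hence \eqref{twisted} is the Euler--Lagrange equation of $E_\mu$.

\begin{lemma}\label{entropy}
For every pair with $\sup\phi=0$,
$$C^{-1}\int(|\nabla h|^2+h_+)\,\omega^n\leq\hat E_\mu(\phi,h)+C(1+J(\phi)).$$
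The constant is locally uniform in $(\alpha,a,\mu)$.
\end{lemma}

\begin{proof}
We have
$$-n\la\chi_h^2,\omega^{n-1}\ra=\int(|\nabla h|^2+2h\Lambda_\omega\chi_0)\,\omega^n-n\la\chi_0^2,\omega^{n-1}\ra,$$
and the last term is non-negative as $\phi\leq0$. The function $\Lambda_\omega\chi_0$ is comparable to $\Lambda_\omega\omega_0=n-\Delta\phi$, and
$$\int h_\pm(n-\Delta\phi)\,\omega^n=n\int h_\pm\,\omega^n+\int\Rea\la\nabla h_\pm,\nabla\phi\ra\,\omega^n.$$
Since $h\geq F$, we have $\int h_-\,\omega^n\leq\int F_-e^F\omega_0^n\leq V$. The result follows from Cauchy--Schwarz.
\end{proof}

\subsection{Convexity}

\begin{proposition}\label{convex}
For all small $\epsilon>0$, two given pairs are joined by a smooth path of pairs $(\phi_t,h_t)$, $0\leq t\leq1$, with
$$\frac{d^2}{dt^2}\hat E_\mu(\phi_t,h_t)\geq-C\epsilon.$$
Here $C$ is independent of $\epsilon$, and as $\epsilon\to0$ the path $\phi_t$ converges uniformly to the weak geodesic between its endpoints.
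\end{proposition}

\begin{proof}
Let $A=\{0\leq t\leq1\}$, where $t=-\log|w|^2$, and let $dA=\frac{i}{2\pi}|w|^{-2}dw\wedge d\bar w$. By Chen \cite{Chen}, there is a smooth $S^1$-invariant function $\Phi=(\phi_t)$ on $X\times A$ with the given boundary values such that $\Omega=\omega_0+dd^c\Phi$ is K\"ahler and
$$\Omega^{n+1}=(n+1)\epsilon\,\omega_0^n\wedge dA.$$
Moreover $\Phi$ and $dd^c\Phi$ are bounded independently of $\epsilon$, and $\Phi$ converges to the weak geodesic. Put $\kappa=\ddot\phi-|\nabla\dot\phi|^2$. Then $\kappa=\epsilon e^{-F}\leq C$ and $|dw/w|^2_\Omega=1/\kappa$.

Let $h$ solve the linear Dirichlet problem
$$(\chi_0-dd^ch)\wedge\Omega^n=0$$
on $X\times A$, with the given boundary values. Choose $B$ with $\chi_0\leq B\omega_0$. Then $h+B\Phi+B't(1-t)$ is $\Omega$-superharmonic for a large $B'$ independent of $\epsilon$, so $h\geq-C$.

We next compare $h$ with $f$. We have $F=\log\epsilon+\log|dw/w|_\Omega^2$ and $\Ric\Omega=\Ric\omega_0$. The Bochner formula for the holomorphic form $dw/w$ bounds $\Delta_\Omega F$ below by the Ricci curvature in the direction normal to the fibres. That is,
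$$\Delta_\Omega F\geq\Lambda_\Omega\Ric\omega_0-\Lambda_{\omega_{\phi_t}}\Ric\omega_0.$$
Since $\omega_{\phi_t}\leq C\omega_0$, it follows that
$$\Delta_\Omega(f-h)\geq-a(n+1)-\Lambda_{\omega_{\phi_t}}\Ric\omega_0\geq-C(1+e^{-F}).$$
Suppose that $f-h-C'\epsilon t(1-t)$ has a positive maximum. It is attained in the interior, at a point where $F\geq h+a\Phi\geq-C$. There $2C'e^F\leq C(1+e^{-F})$, which is false for large $C'$. So $h_t=h+C'\epsilon t(1-t)$ defines a path of pairs.

The form $\chi_h$ is primitive with respect to $\Omega$, so $\chi_h^2\wedge\Omega^{n-1}\leq0$. Also $\Omega^{n+1}>0$ and $\ddot\phi>0$. By (D2), $\hat E_\mu(\phi_t,h)$ is convex in $t$. Replacing $h$ by $h_t$ adds a constant multiple of $\epsilon t(1-t)$.
\end{proof}

\begin{corollary}\label{minimiser}
If $\phi_*$ is a solution, then $\hat E_\mu(\phi,h)\geq E_\mu(\phi_*)$ for every pair $(\phi,h)$.
\end{corollary}

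\begin{proof}
Join $(\phi_*,f_*)$ to $(\phi,h)$ as above. We have $h_t\geq f_t$ with equality at $t=0$, and $\sigma>0$ at $t=0$. So the initial derivative of the energy is non-negative by \eqref{variation}. Now let $\epsilon\to0$.
\end{proof}

\subsection{The linearisation}

\begin{proposition}\label{linear}
At a solution, the linearisation of \eqref{twisted} is invertible modulo constants. Hence solutions persist, and vary smoothly, under small changes of $(\alpha,a,\mu)$.
\end{proposition}

\begin{proof}
The linearisation is elliptic, with leading term a multiple of $\Delta^3$, and is self-adjoint since it is the Hessian of $E_\mu$. We compute this Hessian along the path $\phi+tv+\frac12t^2|\nabla v|^2$.

At $t=0$ the form $\Omega=\omega_0+dd^c\Phi$ on the total space has the null vector $\xi=\partial_t-\nabla^{1,0}v$, where we regard $t$ as twice the real part of a complex coordinate. We have $\dot F=\Delta v$ and $\ddot F=\Delta|\nabla v|^2-|v_{j\bar k}|^2$. The Bochner formula for $|\nabla v|^2$ then shows that the form $\chi=\Ric\omega_0-dd^cF+a\Omega$ on the total space satisfies $\chi(\xi,\bar\xi)=-|v_{jk}|^2$. By (D2), the Hessian is
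$$2\int\left(\sigma|v_{jk}|^2+|\iota_\xi\chi|^2\right)\omega^n+\int|\nabla v|^2\mu,$$
where $\iota_\xi\chi$ is restricted to the fibre. This vanishes only if $v$ is a holomorphy potential, hence constant. The two sides of \eqref{twisted} always have the same integral, so the implicit function theorem applies.
\end{proof}

\begin{proposition}\label{coercive}
Suppose there is a solution $\phi_*$ for $(\alpha,a,\mu)$. Then it is unique up to a constant. Moreover there is a $\delta>0$ such that, for every $(\alpha',a')$ near $(\alpha,a)$, the functional $\hat E_\mu-\delta J$ is bounded below on pairs.
\end{proposition}

\begin{proof}
Let $(\alpha_j,a_j)\to(\alpha,a)$, with volumes $V_j$ and smoothly converging reference forms. Let $\phi_j\to\phi_*$ be the solutions given by Proposition \ref{linear}, with metrics $\omega_j$. Suppose that $(\psi_j,h_j)$ are pairs such that $u_j=\psi_j-\phi_j$ has supremum zero and
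$$\hat E_\mu(\psi_j,h_j)-E_\mu(\phi_j)\to0,\qquad\AM(\psi_j)-\AM(\phi_j)\to-bV.$$
We claim that $b=0$.

We may assume that $u_j\to u$ in $L^1$, and then $\sup u=0$. Let $\nu$ be a smooth volume form of mass $V$, and put $\nu_j=V_j\nu/V$ and $J_j(\phi)=\int\phi\,\nu_j-\AM(\phi)$. For small $\epsilon>0$ there is a solution for the twist $\mu+\epsilon\nu_j$ within $C\epsilon$ of $\phi_j$. Applying Corollary \ref{minimiser} to both solutions gives
$$\hat E_\mu(\psi_j,h_j)+\epsilon J_j(\psi_j)\geq E_\mu(\phi_j)+\epsilon J_j(\phi_j)-C\epsilon^2.$$
Letting $j\to\infty$ and then $\epsilon\to0$, we obtain $\int u\,\nu\geq-bV$. As $\nu$ is arbitrary, $u\geq-b$.

Put $v_j=(u_j+b)_-$. Since $u$ is bounded, $\int e^{pv_j}\omega_0^n\to V$ for every $p>0$, by \cite{DK}. The entropies $\int F_+\,\omega_{\psi_j}^n$ are bounded by Lemma \ref{entropy}. The inequality $pv_je^F\leq e^{pv_j}+F_+e^F$ now shows that $\int v_j\,\omega_{\psi_j}^n\to0$. Since $\int u_j\,\omega_{\psi_j}^k\wedge\omega_j^{n-k}$ decreases with $k$,
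$$(n+1)(\AM(\psi_j)-\AM(\phi_j))\geq\int u_j\,\omega_j^n+n\int u_j\,\omega_{\psi_j}^n.$$
In the limit, $\int u\,\omega_{\phi_*}^n\leq-bV$. Hence $u=-b$, and $b=0$ as claimed.

Any two solutions are minimisers, so the claim applied to a constant sequence proves uniqueness. The claim also gives a $\delta>0$ with the following property, for all nearby parameters and their solutions $\phi'$. If a pair $(\psi,h)$ has $\sup(\psi-\phi')=0$ and $T=\AM(\phi')-\AM(\psi)\in[1,2]$, then its energy exceeds the minimum by at least $\delta$.

Now take such a pair with $T\geq2$. The weak geodesic from $\phi'$ to $\psi$ lies between $\psi$ and $\phi'$, and $\AM$ is affine along it. Applying Proposition \ref{convex} at $t=3/(2T)$ and letting $\epsilon\to0$ gives $\hat E_\mu(\psi,h)-E_\mu(\phi')\geq2\delta T/3$. This proves the result.
\end{proof}

\subsection{The a priori estimate}

Our goal is the following.

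\begin{theorem}\label{estimate}
Let $a$ vary in a compact set and let $\mu$ vary in a set bounded in $C^\infty$. Then the solutions $\phi$ with $\sup\phi=0$, $J(\phi)\leq A$ and $E_\mu(\phi)\leq A$ are bounded in $C^\infty$, and satisfy $\omega_\phi\geq C^{-1}\omega_0$.
\end{theorem}

It is convenient to replace $a$ by a large constant $b$. In this subsection only, we write
$$f=F-b\phi,\qquad\chi_0=\Ric\omega_0+b\omega_0,\qquad\chi=\Ric\omega+b\omega=\chi_0-dd^cf,$$
and
$$\sigma=\Lambda_\omega\chi,\qquad\tau=\Lambda_\omega\chi_0,\qquad y=|\nabla f|^2,\qquad D=\Delta f=\tau-\sigma.$$
For $b\geq a+1$ we have $\sigma\geq1$, and \eqref{twisted} takes the form
\begin{equation}\label{rough}
2\Delta\sigma=\sigma^2-|\chi|^2+R,\qquad|R|\leq C(\sigma+e^{-F}).
\end{equation}
By Lemma \ref{entropy}, $\int f_+\,\omega^n\leq C$. For a real $(1,1)$-form $\eta$ we put $\eta(\nabla f)=\eta_{j\bar k}f_{\bar j}f_k$.

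\subsubsection{The Bochner identity}

Let $\iota:(X,\omega)\to(X,\chi_0)$ be the identity map, with derivatives $\iota_j$ and $B_{jk}=\nabla_k\iota_j=B_{kj}$. Then $\tau=\sum|\iota_j|^2$ and $\tau_k=\sum_j\la B_{jk},\iota_j\ra$. The Chern--Lu formula is
$$\Delta\tau=|B|^2+\la\Ric\omega,\chi_0\ra-\scR,$$
where $\scR$ is the double $\omega$-trace of the curvature tensor of $\chi_0$. Since $\chi_0/b\to\omega_0$ smoothly as $b\to\infty$, we may fix $b$ so that $|\scR|\leq\tau^2/4$. Set $\Xi_{jk}=f_j\iota_k+f_k\iota_j$, so that
\begin{equation}\label{Xi}
|\Xi|^2=2\tau y+2\chi_0(\nabla f),\qquad\la B,\Xi\ra=2\la\nabla\tau,\nabla f\ra.
\end{equation}

\begin{lemma}\label{bochner}
Let $W=y+2\sigma+2\tau$ and $\square u=e^{-f/2}\Delta(e^{f/2}u)$. Then
$$\square W=\left|f_{jk}+\tfrac12f_jf_k\right|^2+2\left|B+\tfrac12\Xi\right|^2+\tau^2+|\chi_0|^2-2\scR-by-2b\tau+R.$$
\end{lemma}

\begin{proof}
We have $\square u=\Delta u+\Rea\la\nabla f,\nabla u\ra+(\frac14y+\frac12D)u$. The Bochner formula, \eqref{rough} and the Chern--Lu formula give
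\begin{align*}
\square y&=\left|f_{jk}+\tfrac12f_jf_k\right|^2+|\chi_0-\chi|^2+\chi_0(\nabla f)-by+2\Rea\la\nabla D,\nabla f\ra+\tfrac12Dy,\\
2\square\sigma&=\sigma^2-|\chi|^2+R+2\Rea\la\nabla\sigma,\nabla f\ra+\tfrac12\sigma y+D\sigma,\\
2\square\tau&=2|B|^2+2\la\chi,\chi_0\ra-2b\tau-2\scR+2\Rea\la\nabla\tau,\nabla f\ra+\tfrac12\tau y+D\tau.
\end{align*}
Adding these and using \eqref{Xi} gives the result.
\end{proof}

Write $[u]=\int ue^{f/3}\omega^n$.

\begin{lemma}\label{weighted}
We have $[\,|B|^2+y+\tau\,]\leq C[1]$.
\end{lemma}

\begin{proof}
Integration by parts gives
\begin{align*}
[\square W]&=\left[W\left(\tfrac1{36}y-\tfrac16D\right)\right],\\
[\Rea f_{jk}f_{\bar j}f_{\bar k}]&=\left[\chi(\nabla f)-\chi_0(\nabla f)-yD-\tfrac13y^2\right],\\
[\Rea\la\nabla\tau,\nabla f\ra]&=-\left[\tau D+\tfrac13\tau y\right].
\end{align*}
Since $\chi^2-\chi_0^2=-dd^cf\wedge(\chi+\chi_0)$, it also gives
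$$[\sigma^2-|\chi|^2]=[\tau^2-|\chi_0|^2]+\tfrac13\left[(\sigma+\tau)y-\chi(\nabla f)-\chi_0(\nabla f)\right].$$
By \eqref{rough} the left side equals $[\frac29\sigma y+\frac23\sigma D-R]$. Hence
$$[\chi(\nabla f)]=\left[3(\tau^2-|\chi_0|^2+R)+\left(\tfrac13\sigma+\tau\right)y-\chi_0(\nabla f)-2\sigma D\right].$$
We rewrite the squares in Lemma \ref{bochner} as
\begin{align*}
\left|f_{jk}+\tfrac12f_jf_k\right|^2&=\left|f_{jk}+\tfrac13f_jf_k\right|^2+\tfrac13\Rea f_{jk}f_{\bar j}f_{\bar k}+\tfrac5{36}y^2,\\
2\left|B+\tfrac12\Xi\right|^2&=2\left|B+\tfrac13\Xi\right|^2+\tfrac43\Rea\la\nabla\tau,\nabla f\ra+\tfrac59(\tau y+\chi_0(\nabla f)).
\end{align*}
On substituting, the terms in $y^2$ cancel and we obtain
\begin{multline*}
\Big[\left|f_{jk}+\tfrac13f_jf_k\right|^2+2\left|B+\tfrac13\Xi\right|^2+\tfrac29(\sigma+\tau)y-\tfrac19\chi_0(\nabla f)\\
+\tfrac13\sigma^2+\tfrac23\sigma\tau+\tau^2-2\scR\Big]=[by+2b\tau-2R].
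\end{multline*}
Now $\chi_0(\nabla f)\leq\tau y$ and $|\Xi|^2\leq4\tau y$, while $[y]=3[\sigma-\tau]$. Therefore
$$[\,|B|^2+\sigma^2+\tau^2\,]\leq C[\sigma+\tau+e^{-F}].$$
By H\"older's inequality, $[e^{-F}]\leq V^{1/3}\left(\int e^{-b\phi/2}\omega_0^n\right)^{2/3}$. This is bounded, by the uniform Skoda theorem for potentials of bounded energy \cite{GZ}. Finally $[1]\geq V$ by Jensen's inequality, and the result follows.
\end{proof}

\subsubsection{Non-collapsing}

The next result does not use the equation.

\begin{lemma}\label{noncollapse}
Given $A$, $b\geq0$ and $\delta>0$, there is a $\kappa>0$ with the following property. Suppose that $J(\phi)\leq A$, and that $\eta$ is a smooth function supported in a compact set $U$ with $\int_U\omega\wedge\omega_0^{n-1}\leq\kappa$. Then
$$\int\eta^2e^{b\phi}\omega_0^n\leq\delta\int\left(|\nabla\eta|^2+\eta^2\Lambda_\omega\omega_0\right)e^{b\phi}\omega_0^n.$$
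\end{lemma}

\begin{proof}
Normalise $\sup\phi=0$. Using a fixed partition of unity, which accounts for the last term, we may assume that $U$ lies in a relatively compact ball of a coordinate chart. There $\omega=dd^cu$, where $u-\phi$ is a fixed smooth function. We may replace $e^{b\phi}\omega_0^n$ by $e^{bu}d\lambda$, with $d\lambda$ the Lebesgue measure.

On the intersection of the ball with a complex line $\ell$, the metric $e^{bu}|dz|^2$ has non-positive curvature. It therefore satisfies the Euclidean isoperimetric inequality \cite{BR}, and so
$$\int_\ell\eta^2e^{bu}d\lambda\leq\frac1{4\pi}\left(\int_\ell|d(\eta|_\ell)|\,e^{bu/2}d\lambda\right)^2\leq C\,m(\ell)\int_\ell|\nabla\eta|^2e^{bu}d\lambda.$$
Here $m(\ell)=\int_{U\cap\ell}\omega$, and the second step is Cauchy--Schwarz. Thus for every direction $\theta\in\pr^{n-1}$ and every $\epsilon>0$,
\begin{equation}\label{direction}
\int_{\{x\,:\,m(x+\C\theta)\leq\epsilon\}}\eta^2e^{bu}d\lambda\leq C\epsilon\int|\nabla\eta|^2e^{bu}d\lambda.
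\end{equation}

By Crofton's formula, the average of $m(x+\C\theta)$ over $\theta$ is
$$\int_U\omega\wedge(dd^c\log|z-x|^2)^{n-1}\leq\nu(u,x,r)+Cr^{2-2n}\kappa,$$
where $\nu(u,x,r)$ is the Lelong ratio of $dd^cu$ on the ball of radius $r$ about $x$. We claim that $\nu(u,x,r)\to0$ as $r\to0$, uniformly in $x$ and $\phi$. Otherwise, monotonicity in $r$ would produce an $L^1$-limit of such potentials with a positive Lelong number. But such a limit has finite energy, so its Lelong numbers vanish \cite{GZ}.

Choosing $r$ and then $\kappa$, we make the average at most $\epsilon/2$. For each $x$, at least half of all directions then satisfy $m(x+\C\theta)\leq\epsilon$. Averaging \eqref{direction} over $\theta$ and taking $\epsilon$ small proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
We first bound $[1]$. Let $\beta$ be a smooth cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $K,T\geq1$ set
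$$\eta=\beta(\tau/K)\,\beta(T+2-f)\,e^{2f/3}.$$
Note that $e^{b\phi}\omega_0^n=e^{-f}\omega^n$ and $|\nabla\tau|^2\leq\tau|B|^2$. By Lemma \ref{weighted} we may fix $K$ so that $[\tau]\leq K[1]/2$. Then, with $C$ independent of $T$,
$$\int\left(|\nabla\eta|^2+\eta^2\Lambda_\omega\omega_0\right)e^{-f}\omega^n\leq C[1],\qquad\int\eta^2e^{-f}\omega^n\geq\tfrac12[1]-e^{(T+1)/3}V.$$
The support of $\eta$ lies in $U=\{\tau\leq2K,\ f\geq T\}$, and
$$\int_U\omega\wedge\omega_0^{n-1}\leq CK^{n-1}\int_U\omega^n\leq C/T.$$
Applying Lemma \ref{noncollapse} with $\delta$ small and $T$ large gives $[1]\leq C$.

Since $f\geq F$, the density $e^F$ is now bounded in $L^{4/3}(\omega_0^n)$. So $\phi$ is bounded, by Ko\l odziej's theorem \cite{Kol}. At a minimum of $F+C'\phi$, with $C'$ large, the bound $S>-na$ gives $\Lambda_\omega\omega_0\leq C$, and hence $F\geq-C$ at that point. Thus $F\geq-C$ everywhere.

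Lemma \ref{bochner} now shows that $P=e^{f/2}W$ satisfies $\Delta P\geq-CP$. Moreover $\int P^{2/3}\omega^n=[W^{2/3}]\leq C$, by Lemma \ref{weighted} and the identity $[y]=3[\sigma-\tau]$. By Guo--Phong--Song--Sturm \cite[Theorem 2.1]{GPSS}, metrics in a fixed class with $F\geq-C$ and $\int|F|^{n+1}\omega^n\leq C$ satisfy a uniform Sobolev inequality. Moser iteration therefore gives $P\leq C$.

As $W\geq2$ and $f\geq-C$, it follows that $F$, $\tau$, $\sigma$ and $|\nabla f|$ are bounded. So $\omega$ is uniformly equivalent to $\omega_0$, and $F$ is uniformly Lipschitz. The Evans--Krylov estimate for H\"older data \cite{Wang} bounds $\phi$ in $C^{2,\gamma}$. The equation $\Delta f=\tau-\sigma$ then bounds $\chi$ in every $L^p$, and \eqref{twisted} bounds $\sigma$ in $C^{1,\gamma}$. Schauder estimates, applied in turn to $\omega^n=e^F\omega_0^n$, to $\Delta f=\tau-\sigma$ and to \eqref{twisted}, give all higher derivatives.
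\end{proof}

\subsection{The continuity method}\label{sec-continuity}

We return to the original meaning of $f$, $\chi$ and $\sigma$. Let $\bar\sigma$ be the average of $\sigma$. Replacing $a$ by $a+\lambda$ replaces $c$ by $c+2n\lambda(\bar\sigma+a)+n(n+1)\lambda^2$. For $\lambda\geq0$ set
$$m_\lambda=m+2n\lambda(\bar\sigma+a)+\lambda^2,\qquad c_\lambda=c_\mu+(n^2+n-1)\lambda^2>0.$$
For a large number $\lambda_1$, define $\mu^*$ by requiring that $\omega_0$ satisfy \eqref{twisted} with parameters $a+\lambda_1$, $c_{\lambda_1}$ and $\mu^*$. The function $\mu^*/\omega_0^n$ has average $m_{\lambda_1}\geq\lambda_1^2$ and oscillation $O(\lambda_1)$. So we can fix $\lambda_1$ with $\mu^*>0$. For $0\leq\lambda\leq\lambda_1$ put
$$\mu_\lambda=(1-\lambda/\lambda_1)\mu+\frac{m_\lambda-(1-\lambda/\lambda_1)m}{m_{\lambda_1}}\,\mu^*.$$
This form is non-negative and has mass $m_\lambda V$. The path $(a+\lambda,\mu_\lambda)$ joins $(a,\mu)$ to parameters for which $\omega_0$ is a solution.

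Let $\hat E^\lambda$ and $E^\lambda$ be the energies along the path. We identify a pair $(\phi,h)$ for $a$ with the pair $(\phi,h-\lambda\phi)$ for $a+\lambda$. Multilinearity gives
\begin{equation}\label{path}
\hat E^\lambda=\hat E^0-2n\lambda\la\chi_h,\omega^n\ra-\lambda^2\AM(\phi)+\int\phi\,(\mu_\lambda-\mu).
\end{equation}
If $\sup\phi=0$, then $-\la\chi_h,\omega^n\ra=\int h\,\omega^n-\la\chi_0,\omega^n\ra\geq\int F\omega^n\geq0$. Hence
\begin{equation}\label{monotone}
\hat E^\lambda\geq\hat E^0-C.
\end{equation}

\begin{theorem}\label{existence}
The following are equivalent: there is a solution for $(a,\mu)$; the functional $\hat E_\mu$ is coercive on pairs; the functional $E_\mu$ is coercive.
\end{theorem}

\begin{proof}
The first statement implies the second by Proposition \ref{coercive}, and the second implies the third. Suppose that $E_\mu$ is coercive. The set of $\lambda\in[0,\lambda_1]$ admitting a solution $\phi_\lambda$ contains $\lambda_1$, and is open by Proposition \ref{linear}. By Corollary \ref{minimiser}, $E^\lambda(\phi_\lambda)\leq E^\lambda(0)=0$. So $J(\phi_\lambda)$ is bounded, by \eqref{monotone}. The set is therefore closed, by Theorem \ref{estimate} and \eqref{min-principle}.
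\end{proof}

\subsection{Existence implies stability}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Parts (i) and (ii) follow from Theorem \ref{existence}, Corollary \ref{minimiser} and Proposition \ref{coercive}, with $\mu=0$. For (iii), Proposition \ref{coercive} and \eqref{normalised} reduce us to the following statement: if $\hat E\geq\delta J-C$, then $\sfZ_a(\X,\L)\geq\delta\|(\X,\L)\|$ for every test configuration.

Embed $\X$ equivariantly in $\pr^r\times\C$ using a multiple of $\L$. The Fubini--Study metric induces a ray of K\"ahler potentials $\phi_t$. A smooth $S^1$-invariant metric on the $\Q$-line bundle $K_{\X/\C}$ induces volume forms $\nu_t$ on $X$.

Holomorphic $(n+1)$-forms on the ambient space restrict to sections of $K_\X$ on the regular locus. By normality, suitable powers of them extend across the singular locus, so they are locally bounded. It follows that $\omega_{\phi_t}^n\leq C\nu_t$. Thus the equation $e^{h_t+a\phi_t}\omega_0^n=C\nu_t$ defines a ray of pairs, and $\chi_{h_t}$ is the curvature of a smooth metric on $a\L-K_{\X/\C}$. By (D3), applied on a resolution, the asymptotic slopes of $\hat E(\phi_t,h_t)$ and $J(\phi_t)$ are $\sfZ_a(\X,\L)$ and $\|(\X,\L)\|$.
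\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-walls}]
Replacing $a$ by $a+\lambda$ adds $2n\lambda M$ to $E$, where $M$ is the Mabuchi functional. So the $a$ for which $E$ is coercive form an interval, which is open by Proposition \ref{linear}. If there is a cscK metric then $M$ is coercive \cite{BDL}. As $E\geq-C(1+J)$ by Lemma \ref{entropy}, the interval then contains all large $a$.

Similarly, $\sfZ_{a+\lambda}-\sfZ_a$ is $2n\lambda$ times the Donaldson--Futaki invariant. If the interval is unbounded, this invariant is non-negative on smooth test configurations, by Theorem \ref{thm-main}(iii). This implies K-semistability.
\end{proof}

\section{The case of surfaces}

We now complete the proof of Theorem \ref{thm-surface}. Throughout this section $n=2$, $\alpha=c_1(L)$, and we assume that there is no solution for $(a,0)$. We will show that $(X,L)$ is not uniformly $Z$-stable.

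\subsection{Preliminaries on finite energy potentials}

Let $(\E^1,d_1)$ be the space of finite energy potentials \cite{Dar}, normalised so that $d_1(\phi,\psi)=\AM(\psi)-\AM(\phi)$ for $\phi\leq\psi$. Put
$$J_\phi(\psi)=\int(\psi-\phi)\,\omega_\phi^2-\AM(\psi)+\AM(\phi)\geq0.$$
We use the following standard consequences of \cite{Dar}, \cite[Theorem 1.8]{BBEGZ} and \cite[Lemma A.2]{BBJ}. They hold for potentials within distance $t\geq1$ of zero. Here and below $\gamma>0$ is a universal exponent, which may decrease from line to line.
\begin{enumerate}[(P1)]
\item $\int|\phi-\psi|\,\omega_{u_1}\wedge\omega_{u_2}\leq C\,d_1(\phi,\psi)^\gamma t^{1-\gamma}$.
\item $d_1(\phi,\psi)\leq C(1+J_\phi(\psi)^\gamma t^{1-\gamma}+k)$, where $k$ may be taken to be either $|\sup\phi-\sup\psi|$ or $|\int(\phi-\psi)\,\omega_\phi^2|$.
\item $J(\psi)\leq C(J(\phi)+J_\phi(\psi))$ and $\int|\nabla(\psi-\phi)|^2\omega_\phi^2\leq C\,d_1(\phi,\psi)$.
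\end{enumerate}

We also use Li's theorem \cite[Theorem 1.2]{Li} that a geodesic ray $\phi_t$ in $\E^1$ with entropy $O(t)$ is maximal. Suppose also that $\sup\phi_t=0$. By \cite[Sections 5--6]{BBJ}, there are then test configurations with semiample polarisation, indexed by $j$, and smooth semipositive metrics on them, whose rays $\Phi^j_t\leq0$ satisfy
\begin{equation}\label{approx}
\limsup_{t\to\infty}\frac{d_1(\Phi^j_t,\phi_t)}{t}=\epsilon_j\to0.
\end{equation}

\subsection{A ray shadowed by solutions}

\begin{proposition}\label{shadow}
There are a geodesic ray $\phi_t$ in $\E^1$ and smooth K\"ahler potentials $u_t,\phi_t'$, all with supremum zero, with the following properties as $t\to\infty$.
\begin{enumerate}[(i)]
\item $\AM(\phi_t)=-t$, and $\phi_t$ has entropy $O(t)$.
\item $d_1(u_t,\phi_t)=o(t)$, $d_1(\phi'_t,\phi_t)\leq1$ and $E(u_t)\leq C$.
\item Let $\omega=\omega_{u_t}$ and $\chi=\Ric\omega+a\omega$. Whenever $\omega+dd^cv\geq0$,
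$$\int v\chi^2\geq-C-C\int|v|\left(\omega^2+\omega_0^2+\omega_{\phi'_t}^2\right)-C\left|\int v\,\chi\wedge\omega\right|.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the path of Section \ref{sec-continuity} with $\mu=0$. There is a $\lambda_*\geq0$ such that solutions exist for all $\lambda>\lambda_*$ but not for $\lambda_*$. Write $\hat E^*=\hat E^{\lambda_*}$. This functional is not coercive, by Theorem \ref{existence}. On the other hand, $\hat E^\lambda$ is bounded below for $\lambda>\lambda_*$. On pairs with $\hat E^*\leq0$, Lemma \ref{entropy} and \eqref{path} give $\hat E^\lambda-\hat E^*\leq C(\lambda-\lambda_*)J+C$. Hence
\begin{equation}\label{semistable}
\hat E^*\geq-\eta J-C_\eta\qquad\text{for every }\eta>0.
\end{equation}

Choose pairs $(\psi_k,h_k)$ with $\sup\psi_k=0$, $T_k=-\AM(\psi_k)\to\infty$ and $\hat E^*\leq T_k/k$. Let $\psi_{k,t}$, $0\leq t\leq T_k$, be the weak geodesic from $0$ to $\psi_k$. By Proposition \ref{convex}, $\psi_{k,t}$ is a uniform limit of potentials of pairs with $\hat E^*\leq t/k+o(1)$. By Lemma \ref{entropy} its entropy is at most $C(1+t)$.

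Normalised potentials of bounded entropy form a $d_1$-compact set \cite[Theorem 2.17]{BBEGZ}. So a subsequence of these geodesics converges to a ray $\phi_t$ satisfying (i). For each $t$ there is then a pair $(\phi_t',h_t')$ with $\sup\phi_t'=0$, $d_1(\phi_t',\phi_t)\leq1$ and $\hat E^*\leq1$.

Fix $0<\epsilon<c_{\lambda_*}$. Up to a constant, the energy for the twist $\mu_{\lambda_*}+\epsilon\omega_{\phi_t'}^2$ is $\hat E^*+\epsilon J_{\phi_t'}$. This is coercive by \eqref{semistable}, so Theorem \ref{existence} gives a solution $u_t$. By Corollary \ref{minimiser},
$$E^{\lambda_*}(u_t)+\epsilon J_{\phi_t'}(u_t)\leq1.$$
Together with \eqref{semistable} and (P3), this gives $J_{\phi_t'}(u_t)=o(t)$. Then (ii) follows from (P2) and \eqref{monotone}.

For (iii), put $\chi_*=\chi+\lambda_*\omega$ and $\sigma_*=\Lambda_\omega\chi_*>0$. In dimension two, the equation satisfied by $u_t$ is
$$2\chi_*^2=2\Delta\sigma_*\,\omega^2-4(a+\lambda_*)\chi_*\wedge\omega+(c_{\lambda_*}-\epsilon)\omega^2+\mu_{\lambda_*}+\epsilon\omega_{\phi_t'}^2.$$
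Multiply by $v$ and integrate. Since $\Delta v\geq-2$ and $\sigma_*>0$,
$$\int v\Delta\sigma_*\,\omega^2=\int\sigma_*\Delta v\,\omega^2\geq-2\int\sigma_*\,\omega^2,$$
and the right side is a topological constant.
\end{proof}

From now on we write $u=u_t$, with associated $\omega$, $f=F-au$ and $\chi$. Constants are independent of $t$ and of the parameter $s$ below. By Lemma \ref{entropy},
\begin{equation}\label{linear-growth}
\int(|\nabla f|^2+|f|)\,\omega^2\leq Ct,\qquad|\la\chi,\omega^2\ra|+|\la\chi^2,\omega\ra|\leq Ct.
\end{equation}
We restrict to a sequence $t\to\infty$ along which
$$-\la\chi,\omega^2\ra/t\to p,\qquad\la\chi^2,\omega\ra/t\to q.$$
Since $E(u)=-2\la\chi^2,\omega\ra+c\AM(u)\leq C$, we have
\begin{equation}\label{q-bound}
2q\geq-c.
\end{equation}

\subsection{The Ricci iteration}

For small $s>0$ the form $\omega_0-s\chi_0$ is K\"ahler, with volume $V_s$. For a potential $\psi$ with $\omega_0-s\chi_0+dd^c\psi\geq0$, put
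\begin{equation}\label{AMs}
\AM_s(\psi)=\tfrac13\la(\omega_\psi-s\chi_0)^3\ra=\AM(\psi)-s\la\chi_0,\omega_\psi^2\ra+s^2\int\psi\,\chi_0^2.
\end{equation}
This functional is concave, with derivative $(\omega_\psi-s\chi_0)^2$. If $\psi\leq0$, then
\begin{equation}\label{AMs-bound}
\AM_s(\psi)\leq(1-Cs)\AM(\psi).
\end{equation}

\begin{lemma}\label{close}
Let $s\leq\epsilon$ be small, and let $\psi$ be as above. Suppose that
$$\sup\psi\leq\epsilon t,\qquad\int(\psi-u)\,\omega^2\leq\epsilon t,\qquad\AM_s(\psi)\geq\AM(u)-\epsilon t.$$
Then $d_1(\psi,u)\leq C(1+\epsilon^\gamma t)$.
\end{lemma}

\begin{proof}
By \eqref{AMs-bound}, $\AM(\psi)\geq\AM(u)-C\epsilon t$, and so $d_1(0,\psi)\leq Ct$. Since $J_u(\psi)\geq0$, both $J_u(\psi)$ and $|\int(\psi-u)\,\omega^2|$ are at most $C\epsilon t$. Now apply (P2).
\end{proof}

By the Aubin--Yau theorem there is a smooth family $\psi_s$ such that $\omega_s=\omega_{\psi_s}-s\chi_0$ is K\"ahler and
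\begin{equation}\label{iteration}
\omega_s^2=e^{(\psi_s-(1-sa)u)/s}\omega_0^2.
\end{equation}
Write $\psi_s=u+sf_s$ and $\chi_s=\chi_0-dd^cf_s$. Then
$$\omega_s=\omega-s\chi_s,\qquad\omega_s^2=e^{f_s-f}\omega^2.$$
We study the function $g(s)=\AM_s(\psi_s)$.

\begin{proposition}\label{expansion}
For small $s>0$,
$$-1+ps+qs^2-Cs^{2+\gamma}\leq\liminf_{t\to\infty}\frac{g(s)}t\leq\limsup_{t\to\infty}\frac{g(s)}t\leq-1+ps+Cs^{1+\gamma}.$$
\end{proposition}

\begin{proof}
Put $H(s)=-\la\chi_s,\omega_s^2\ra$. Since $\int\dot f_s\,\omega_s^2=\dot V_s$, we have $g'(s)=H(s)+s\dot V_s$. Choose $A$ with $\chi_0\leq A\omega_0$. Concavity and Jensen's inequality give
$$\AM_s((1-As)u)\leq g(s)+sV_s\log\left(V_s^{-1}\int e^{(a-A)u}\omega_0^2\right).$$
So for fixed $t$ we have $\liminf_{s\to0}g(s)\geq\AM(u)$, and hence
\begin{equation}\label{integrate}
g(s)\geq\AM(u)+\int_0^sH-C.
\end{equation}

As $u\leq0$, equation \eqref{iteration} gives $\int e^{\psi_s/s}\omega_0^2\leq V_s$, so that $\sup\psi_s\leq C$. By Jensen's inequality, $\int f_s\,\omega_s^2\geq-C$. Therefore
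$$H(s)=\int f_s\,\omega_s^2-\la\chi_0,\omega_s^2\ra\geq-C,$$
and $g(s)\geq\AM(u)-C$. Jensen's inequality also gives $\int f_s\,\omega^2\leq\int f\omega^2+C\leq Ct$. Thus Lemma \ref{close} applies to $\psi_s$. Writing $v=\psi_s-u$, we find
\begin{equation}\label{small}
d_1(\psi_s,u)\leq C(s+t^{-1})^\gamma t.
\end{equation}

For the upper bound, concavity gives $\AM(\psi_s)\leq\AM(u)+s\int f\omega^2+C$. By (P1) and \eqref{small},
$$\la\chi_0,\omega_{\psi_s}^2\ra-\la\chi_0,\omega^2\ra=\int v\,\chi_0\wedge(\omega+\omega_{\psi_s})\geq-C(s+t^{-1})^\gamma t.$$
The upper bound now follows from \eqref{AMs}, since $\int f\omega^2-\la\chi_0,\omega^2\ra=-\la\chi,\omega^2\ra$.

For the lower bound, put $\Omega=\omega+\omega_s$ and $k=f_s-f$. By (D1) and Jensen's inequality,
$$H(s)=-\la\chi,\omega_s^2\ra+\int k\,\omega_s^2\geq-\la\chi,\omega^2\ra+s\la\chi,\chi_s,\Omega\ra-C.$$
We have $\chi=\chi_s+dd^ck$ and $s\chi_s\wedge\Omega=\omega^2-\omega_s^2$. Hence
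$$\la\chi,\chi_s,\Omega\ra-\la\chi^2,\Omega\ra=-\int k\,\chi\wedge\Omega=\frac1s\int k(e^k-1)\,\omega^2+\int dk\wedge d^ck\wedge\Omega\geq0.$$
Moreover
$$\la\chi^2,\Omega\ra=2\la\chi^2,\omega\ra+\int v\chi^2-s\la\chi^2,\chi_0\ra.$$
It remains to estimate the last two terms.

Firstly, $\int v\,\chi\wedge\omega=\int v\,\chi_0\wedge\omega+\int dv\wedge d^cf\wedge\omega$. By Proposition \ref{shadow}(iii), (P1), (P3), \eqref{linear-growth} and \eqref{small}, it follows that
$$\int v\chi^2\geq-C(s+t^{-1})^\gamma t.$$
Secondly,
$$\la\chi^2,\chi_0\ra=-2\int f\chi_0^2-\int df\wedge d^cf\wedge\chi_0,$$
while
$$\int f_-\,\omega_0^2=\int f_-\,\omega^2+\int df_-\wedge d^cu\wedge(\omega+\omega_0).$$
As $\chi_0$ is comparable to $\omega_0$, Cauchy--Schwarz and \eqref{linear-growth} give $\la\chi^2,\chi_0\ra\leq Ct$.

Altogether,
$$H(s)\geq-\la\chi,\omega^2\ra+2s\la\chi^2,\omega\ra-Cs(s+t^{-1})^\gamma t-C,$$
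and the lower bound follows from \eqref{integrate}.
\end{proof}

\subsection{The minimal model programme}

Fix a large $j$, and let $\Phi_t=\Phi_t^j$ be as in \eqref{approx}. By equivariant semistable reduction \cite{LX}, after a base change of some degree $d$ this ray comes from a smooth model $(\X,\L)$, with reduced simple normal crossing central fibre and $\L$ relatively semiample. In what follows, all intersection numbers on total spaces are divided by $d$.

The divisor $(1-sa)\L+sK_{\X/\pr^1}$ restricts to the ample class $L_s=L-sN$ on the general fibre. Since $\L$ is relatively nef and big, \cite[Corollary 1.1.5]{BCHM} shows that this divisor has an ample model $(\X_s,\L_s)$ over $\pr^1$. The map $\pi:\X\dashrightarrow\X_s$ is an equivariant birational contraction, and is an isomorphism away from the central fibre. Furthermore, the small positive values of $s$ are a locally finite union of intervals on which $\X_s$ is constant.

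In the interior of such an interval, both $\pi_*\L$ and $K_{\X_s}$ are $\Q$-Cartier, since two independent combinations of them are. Set $G_j(s)=\L_s^3/3$. After adding a multiple of a fibre to $\L_s$, its cube is the volume of a big divisor on $\X$ depending affinely on $s$. So $G_j$ is $C^1$ \cite{BFJ}. In the interior of each interval,
$$\frac{d\L_s}{ds}=-\frac{a\L_s-K_{\X_s/\pr^1}}{1-sa},$$
and therefore
\begin{equation}\label{second-derivative}
\sfZ_a(\X_s,\L_s)=-(1-sa)^2G_j''(s)+c(s)G_j(s).
\end{equation}
Here $c(s)$ is the constant \eqref{def-c} for $L_s$, which tends to $c$ as $s\to0$.

Call $s$ \emph{good} if it lies in the interior of such an interval for every $j$, and $s/(1-sa)$ is rational. The excluded endpoints could exhaust the rational values as $j$ varies, so we also use the weaker notion: $s$ is \emph{rational} if $s/(1-sa)\in\Q$. The next result holds for all rational $s$.

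\begin{proposition}\label{compare}
For small rational $s$ and large $j$,
$$\limsup_{t\to\infty}\left|\frac{g(s)}t-G_j(s)\right|\leq C\epsilon_j^\gamma,\qquad|G_j(s)+1|+\big|\,\|(\X_s,\L_s)\|-1\big|\leq C(s+\epsilon_j)^\gamma,$$
with $C$ independent of $s$ and $j$.
\end{proposition}

\begin{proof}
Terms written $o(t)$ or $O(\cdot)$ may depend on $s$ and $j$. Let $\Psi_t$ be the ray induced by a Fubini--Study metric on $\L_s$, and let $\omega'=\omega_{\Psi_t}-s\chi_0\geq0$. By (D3), $\AM_s(\Psi_t)=G_j(s)t+O(1)$.

Take a common equivariant resolution $\rho:\Y\to\X$, $\rho':\Y\to\X_s$, which is an isomorphism away from the central fibre. Then
$$\rho^*\left((1-sa)\L+sK_{\X/\pr^1}\right)=\rho'^*\L_s+sD,\qquad K_\Y=\rho^*K_\X+D',$$
where $D$ and $D'$ are effective, vertical and $\rho'$-exceptional. The volume forms
$$\nu_t=e^{(\Psi_t-(1-sa)\Phi_t)/s}\omega_0^2$$
are induced by a smooth metric on $\rho^*K_{\X/\pr^1}-D=K_{\Y/\pr^1}-D-D'$.

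We draw two conclusions. Firstly, as $\X$ has reduced normal crossing central fibre,
\begin{equation}\label{mass}
\int\nu_t=O(t^2).
\end{equation}
In particular $\sup\Psi_t\leq o(t)$. Secondly, $\log(\omega'^2/\nu_t)\leq O(1)-\log|e|^2$, where $e$ is the canonical section of $D+D'$, measured in a smooth metric. Since $(D+D')\cdot\rho'^*\L_s^2=0$, (D3) gives
\begin{equation}\label{rel-entropy}
\int\log(\omega'^2/\nu_t)\,\omega'^2\leq O(1).
\end{equation}

By \eqref{iteration},
$$\psi_s-\Psi_t=(1-sa)(u-\Phi_t)+s\log(\omega_s^2/\nu_t).$$
We apply concavity of $\AM_s$ at $\psi_s$ and at $\Psi_t$. Using Jensen's inequality together with \eqref{mass} and \eqref{rel-entropy}, we obtain
$$-\int|u-\Phi_t|\,\omega_s^2-o(t)\leq g(s)-\AM_s(\Psi_t)\leq\int|u-\Phi_t|\,\omega'^2+o(t).$$
Let $T=\max(t,d_1(0,\Psi_t))$. By (P1) and \eqref{approx}, both integrals are at most $C\epsilon_j^\gamma T+o(t)$. Since $g(s)\geq\AM(u)-C$, inequality \eqref{AMs-bound} then shows that $T\leq Ct$ for large $j$ and $t$. This proves the first assertion.

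Next, Jensen's inequality and \eqref{mass} give
$$\int(\Psi_t-u)\,\omega^2\leq\int\left((1-sa)\Phi_t-u\right)\omega^2+s\int F\omega^2+o(t)\leq C(s+\epsilon_j)^\gamma t+o(t).$$
So Lemma \ref{close} gives $d_1(\Psi_t,u)\leq C(s+\epsilon_j)^\gamma t+o(t)$. By (D3), the norm $\|(\X_s,\L_s)\|$ is the slope of $\int\Psi_t(\omega_0-s\chi_0)^2-\AM_s(\Psi_t)$. The second assertion now follows from (P1) and \eqref{AMs}, since $\AM(u)=-t+o(t)$ and $\int|u|\,\omega_0^2\leq C$.
\end{proof}

\subsection{Final steps}

\begin{proof}[Proof of Theorem \ref{thm-surface}]
Existence implies uniform $Z$-stability by Theorem \ref{thm-main}. Suppose that $(X,L)$ is uniformly $Z$-stable but has no solution, so that the constructions above apply.

Fix $j$, and let $s$ be rational and interior to one of the intervals for this $j$. Then $(\X_s,(1-sa)^{-1}\L_s)$ is a test configuration for $L+\frac{s}{1-sa}K_X$. For small $s$, we apply uniform stability to it with $a'=a(1-sa)$. After rescaling, this gives
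$$\sfZ_a(\X_s,\L_s)\geq\delta\|(\X_s,\L_s)\|,$$
with $\delta>0$ independent of $s$ and $j$. By \eqref{second-derivative} and Proposition \ref{compare}, there is an $s_0>0$ such that
$$G_j''(s)\leq-c-\delta/2$$
for all large $j$ and all such $s\leq s_0$. As $G_j$ is $C^1$ and piecewise polynomial, the function $G_j(s)+\frac12(c+\delta/2)s^2$ is concave on $(0,s_0]$.

By Proposition \ref{compare}, for rational $s$ the limits $\lim_jG_j(s)$ and $\lim_tg(s)/t$ exist and agree. Call this limit $G(s)$. Then $G(s)+\frac12(c+\delta/2)s^2$ is concave, and $G(s)=-1+ps+o(s)$ by Proposition \ref{expansion}. Hence
$$G(s)\leq-1+ps-\tfrac12(c+\delta/2)s^2.$$
Comparing with the lower bound in Proposition \ref{expansion} gives $2q\leq-c-\delta/2$. This contradicts \eqref{q-bound}.
\end{proof}

\begin{remark}
The dimension was used in an essential way only in Proposition \ref{expansion}. On a surface, $\la\chi^2,\omega\ra$ is linear in $\omega$, so the equation controls its change under an arbitrary change of metric. An analogue of that proposition is the missing ingredient in higher dimensions.
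\end{remark}

\end{document}
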